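\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\normalfont(\arabic*),leftmargin=*}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BU}{\mathbb{U}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
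\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\ol}{\overline}
\newcommand{\hh}{\hat h}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Lie}{\mathrm{Lie}}

\begin{document}
\title{The geometric Bombieri--Lang conjecture for division points on ramified covers of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a variety of general type over a complex function field with a generically finite map to an abelian variety of arbitrary trace. We study the algebraic points of $X$, of unbounded degree, lying over a subgroup of finite rank. Outside a proper closed subset, their normalized ramification away from any given finite set of places is at least $c(1+\text{height})$ for some $c>0$, unless the cover belongs to an explicit class, for which the bound fails. We also show that Vojta's inequality is an asymptotic equality for these points. The results contain the height bound behind the theorem of Xie--Yuan and Gao, and give function field analogues of conjectures of Zannier and Ih.
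\end{abstract}

\tableofcontents

\section{Introduction}
The geometric Bombieri--Lang conjecture predicts that, on a variety over a function field of characteristic $0$, the rational points outside the special set are accounted for by constant varieties. For varieties finite over abelian varieties, Xie and Yuan \cite{XY1,XY2} proved it under a hyperbolicity or a trace hypothesis, and Gao \cite{Gao1} proved it in general; see also the survey \cite{Xie}. Proofs of Vojta's conjecture for points of bounded degree have since been announced by OpenAI \cite{OAI} and, over function fields, by Peng \cite{Pen}. We do not use these announcements.

For subvarieties of an abelian variety $A$, the definitive theorem is not about rational points. It is the full Mordell--Lang theorem \cite{Bui92,Hru}, which concerns all division points of the Mordell--Weil group and includes the Manin--Mumford conjecture. The goal of this article is to prove the corresponding theorem for ramified covers.

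Every algebraic point of $A$ lifts to a cover of $A$, so the question concerns the field of the lift. Division points are unramified outside a fixed finite set of places, and we determine when their lifts can be so too. These points have unbounded degree, and infinitely many of them have height $0$. Consequently a height inequality with an additive constant, such as Vojta's, cannot decide the question, even if it is granted in unbounded degree.

\subsection{The main result}
Let $K=\CC(B)$ be the function field of a smooth projective curve $B$, and let $A$ be an abelian variety over $K$. Let $\hh$ be the canonical height attached to a symmetric ample line bundle $L$. We view the $\ol K/\CC$-trace $A_0$ as an abelian subvariety of $A_{\ol K}$. By the Lang--N\'eron theorem (cf.\ \cite{Con}), the points of height $0$ form the group
$$
\Gamma_0=A(\ol K)_{\rm tor}+A_0(\CC).
$$
We fix a subgroup $\Gamma_0\subseteq\Gamma\subseteq A(\ol K)$ such that $\Gamma/\Gamma_0$ is a finite-dimensional $\QQ$-vector space. The main example is the division hull of $A(K)+A_0(\CC)$. A subvariety of $A_{\ol K}$ is \emph{special} if it has the form $\tau+H+Y_{\ol K}$, with $\tau$ a torsion point, $H$ an abelian subvariety and $Y$ a subvariety of $A_0$.

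Let $X$ be a smooth projective geometrically connected $K$-variety of positive dimension, $\Delta$ a reduced divisor on $X$, possibly zero, and $f\colon X\to A$ a morphism which is generically finite onto its image $Z$. A prime divisor $E$ of $X_{\ol K}$ is \emph{critical} if $f$ does not contract it, and either $E\subseteq\Delta$ or the valuation ${\rm ord}_E$ is ramified over $\ol K(Z)$. We call $(X,\Delta,f)$ \emph{$\Gamma$-special} if there is a single $\gamma\in\Gamma$ such that $Z-\gamma$ is special and $f(E)-\gamma$ is special for every critical $E$.

For a finite set $S\subseteq B(\CC)$ and $x\in(X\backslash\Delta)(\ol K)$, put
$$
d_S(x)=\frac{1}{[K(x):K]}\sum_{w\nmid S}(e_w-1),\qquad
r_S(x)=d_S(x)+\frac{\#\{w\nmid S:\ x\text{ meets }\Delta\text{ at }w\}}{[K(x):K]}.
$$
Here $w$ runs over the places of $K(x)$, $e_w$ is the ramification index over $K$, and intersections are taken in a fixed projective model of $X$. Thus $r_S(x)=0$ exactly when $x$ is $S$-integral with respect to $\Delta$ and is defined over the maximal extension $K_S$ of $K$ unramified outside $S$.

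\begin{theorem}\label{main}
Let $(X,\Delta,f)$ and $\Gamma$ be as above, and write $X_\Gamma=\{x\in(X\backslash\Delta)(\ol K):f(x)\in\Gamma\}$.
\begin{enumerate}
\item For every $S$ and every $\varepsilon>0$, there is a constant $C$ such that
$$
\bigl|h_{K_X+\Delta}(x)-r_S(x)\bigr|\leq\varepsilon\,\hh(f(x))+C
$$
for all $x\in X_\Gamma$ outside a proper closed subset of $X$.
\item Assume that $K_X+\Delta$ is big and that $(X,\Delta,f)$ is not $\Gamma$-special. For every $S$, there is a constant $c>0$ such that
$$
r_S(x)\geq c\,\bigl(1+\hh(f(x))\bigr)
$$
for all $x\in X_\Gamma$ outside a proper closed subset of $X$.
\item Assume that $(X,\Delta,f)$ is $\Gamma$-special and that $f$ contracts no component of $\Delta$. If $S$ is large enough, the points $x\in X_\Gamma$ with $r_S(x)=0$ are Zariski dense.
\end{enumerate}
\end{theorem}

In particular, \emph{a variety $X$ of general type has, for some $S$, a dense set of $K_S$-points above $\Gamma$ if and only if $(X,0,f)$ is $\Gamma$-special}. The special covers need not be constant.

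\begin{example}
Let $A$ be a non-isotrivial elliptic curve and let $X\to A$ be a cover of genus at least $2$ branched only over the origin. Nonzero torsion points do not meet the origin at places of good reduction. So for large $S$ all their lifts lie in $X(K_S)$, although $X(K)$ is finite.
\end{example}

Without constant or elliptic factors we get finiteness. As in \cite{Gao1}, $\Sp(X)$ is the Zariski closure of the union of the images of non-constant rational maps from abelian varieties to $X_{\ol K}$.

\begin{corollary}\label{finite}
Assume that $A_0=0$ and that $A_{\ol K}$ contains no elliptic curve. Let $f\colon X\to A$ be a finite morphism from a projective variety. For every $S$ there is $c>0$ such that only finitely many $x\in(X\backslash\Sp(X))(\ol K)$ satisfy
$$
f(x)\in\Gamma\qquad\text{and}\qquad d_S(x)\leq c\,\bigl(1+\hh(f(x))\bigr).
$$
\end{corollary}

For a closed immersion this is the Mordell--Lang theorem. The next corollary is a form of Hilbert irreducibility over $K_S$. For torsion points it is an analogue of a conjecture of Zannier \cite{Zan}; see \cite{CDJLZ} for finitely generated groups.

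\begin{corollary}\label{hilbert}
Assume that $A_{\ol K}$ is simple, $A_0=0$ and $\dim A\geq2$. Let $f\colon X\to A$ be finite and surjective, with $X$ normal and geometrically irreducible, and assume that $f_{\ol K}$ has no nontrivial \'etale subcover. For every $S$ and all but finitely many $\gamma\in\Gamma$, the fibre $f^{-1}(\gamma)$ is irreducible over $K_S(\gamma)$.
\end{corollary}

The method also gives the function field analogue of Ih's conjecture on integral torsion points (cf.\ \cite{BIR}), for every abelian variety.

\begin{corollary}\label{ih}
Let $D$ be a reduced divisor on $A$ with a geometric component that is not special. For every $S$, the points of $\Gamma_0$ which are $S$-integral with respect to $D$ are not Zariski dense in $A$.
\end{corollary}

\begin{remark}
(1) Take $\Delta=0$, $X$ of general type and $\Gamma\supseteq A(K)$. Theorem \ref{main}(1) bounds the height on $X(K)$ outside a proper closed subset. By Noetherian induction this gives \cite[Proposition 4.1]{Gao1} over $\CC$, from which the main theorem of that article is deduced. For rational points, abc inequalities on abelian varieties are due to Buium \cite{Bui94} and Gao \cite{Gao2}. In Theorem \ref{main}(1), neither $C$ nor the exceptional set depends on the degree of the point. For Vojta's conjecture over number fields, Levin \cite{Lev} showed that the bound on the degree cannot be dropped in general.

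(2) The condition $f(x)\in\Gamma$ is essential to our proof. We do not describe all of $X(K_S)$, and we do not know whether $\Gamma$ can be enlarged by points of small positive height.
\end{remark}

\subsection{Basic setups}
The height $\hh$ extends to a positive definite quadratic form on $(A(\ol K)/\Gamma_0)_\RR$. For $\xi$ in this space and a subvariety $D\subseteq A_{\ol K}$, let $\mu(D,\xi)$ be the infimum of the real numbers $a$ such that $\{y\in D(\ol K):\hh(y-\xi)\leq a\}$ is Zariski dense in $D$. By the triangle inequality, $\mu(D,\xi)$ is continuous in $\xi$. The essential statement is the following.

\begin{proposition}\label{generic}
Let $\{x_n\}_{n\geq1}\subseteq X_\Gamma$ be a generic sequence in $X$, and put $\gamma_n=f(x_n)$.
\begin{enumerate}
\item Along a subsequence, $h_{K_X+\Delta}(x_n)=r_S(x_n)+o(1+\hh(\gamma_n))+O(1)$.
\item If $r_S(x_n)\to0$ and $\gamma_n\to\xi$ in $(\Gamma/\Gamma_0)_\RR$, then $\mu(f(E),\xi)=0$ for every critical divisor $E$.
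\end{enumerate}
\end{proposition}

It is proved in \S\ref{s3}. In \S\ref{s4} we deduce Theorem \ref{main} with the help of the geometric Bogomolov conjecture, proved in \cite{CGHX}.

\subsection{Key idea: counting on a foliated variety}
We start from the observation in \cite{Gao1} that a section of $X$ meeting the ramification divisor projects to a section tangent to the branch divisor. Gao counts these tangencies on a limit entire curve, which exists only when the height tends to infinity.

We count them instead on Buium's jet group, where the points of $\Gamma$ become leaves of one algebraic vector field. On the Zariski closure of a sequence of leaves, tangency is a condition of codimension $2$. An auxiliary polynomial then shows that the leaf of $\gamma_n$ has only
$$
o\bigl([K(\gamma_n):K]\,(1+\hh(\gamma_n))\bigr)
$$
tangencies. This parallels the codimension two estimate for entire curves in \cite{Yam}, but it remains informative at height $0$.

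For bounded height we must also produce intersections with the ramification divisor outside $S$. We bound the order of contact at every place, so that no intersection can escape to $S$, and then apply the variational principle of Szpiro--Ullmo--Zhang \cite{SUZ} in the form given by Yuan \cite{Yua}. A local bound and equidistribution are combined in a similar way in \cite{BIR}.

\subsection{Notations and terminology}\label{notation}
Let $F$ be a closed subscheme of a projective $K$-variety with a fixed projective model over $B$. Let $x\notin F$ be a point over a finite extension $M/K$, and let $w$ be a place of $M$. We write $i_w(F,x)$ for the order at $w$ of the pullback of the ideal of the closure of $F$. Set
$$
N_S(F,x)=\frac1{[M:K]}\sum_{w\nmid S}i_w(F,x).
$$

A sequence of $\ol K$-points is \emph{generic} in a variety if every proper closed subset over $\ol K$ contains only finitely many terms. By Noetherianity, every sequence has a subsequence which is generic in some subvariety.

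Given Zariski dense subsets $\Omega_n\subseteq X(\ol K)$, there is a generic sequence with $x_n\in\Omega_n$. Indeed, embed $X$ projectively. For $e\leq n$ and $I\subseteq\{1,\dots,n-1\}$, consider the space of sections of $\CO_X(e)$ vanishing at the $x_i$ with $i\in I$. Choose $x_n$ outside the base locus of each such space which is nonzero. By a dimension count, no nonzero section vanishes at infinitely many $x_n$.

By a \emph{reduction} we mean passing to a subsequence, enlarging $S$, changing the models above $S$, or replacing $K$ by a finite extension unramified outside the enlarged $S$. We keep normalizing by degrees over the original field. A reduction does not increase $r_S$, and changes it by a bounded amount. So reductions are allowed in the proof of Proposition \ref{generic}.

\section{Division points as leaves}\label{s2}
After a reduction, $A_0$ and a basis of $\Gamma/\Gamma_0$ are defined over $K$. In this section we may therefore enlarge $\Gamma$ to the division hull of $A(K)$. Choose a non-constant $t\in K$ and put $\partial={\rm d}/{\rm d}t$. We take $S$ so large that, on $U=B\backslash S$, the form ${\rm d}t$ is regular and nowhere zero and $A$ extends to an abelian scheme $\CA$. Each $\gamma\in\Gamma$ then extends to a morphism $U_\gamma\to\CA$, where $U_\gamma\to U$ is the finite \'etale cover with function field $K(\gamma)$.

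\subsection{The jet group}
A \emph{$D$-variety} is a variety $V$ with a derivation of $\CO_V$ extending $\partial$. A closed subvariety is a \emph{$D$-subvariety} if its ideal is stable under the derivation. A point with values in a differential field is \emph{horizontal} if evaluation at it commutes with the derivations. A \emph{$D$-group} is a group object among $D$-varieties.

Let $J_k(A)$ be the $k$-th jet space of $A$ relative to $\partial$. It is an extension of $A$ by a vector group. For each differential field over $K$ there is a homomorphism $j_k$ from the points of $A$ to those of $J_k(A)$, given in affine coordinates by $a\mapsto(a,\partial a,\dots,\partial^ka)$. Let $G_k$ be the Zariski closure of $j_k(\Gamma)$. It is a connected algebraic subgroup, since $\Gamma$ is divisible.

\begin{theorem}[Manin, Buium; cf.\ \cite{Bui92,Mar}]\label{buium}
The dimension of $G_k$ is bounded independently of $k$.
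\end{theorem}

This expresses the fact that the Manin homomorphism has a finite-dimensional kernel containing $\Gamma_0$, and so maps $\Gamma$ into a finite-dimensional $\CC$-vector space.

The maps $G_k\to G_{k-1}$ are surjective with unipotent kernel, hence are isomorphisms for large $k$. Fix such a $k$. The inverse map is a homomorphic section of $J_1(G_{k-1})\to G_{k-1}$, that is, a $D$-group structure. We transport it to $G=G_k$, and write $\pi\colon G\to A$ for the projection. By construction, every point of the form $j_k(a)$ which lies in $G$ is horizontal.

Enlarging $S$, we extend the derivation to a vector field, still written $\partial$, on the closure $\CG$ of $G$ in $J_k(\CA)$. For $\gamma\in\Gamma$, the jet $j_k(\gamma)$ extends to an integral curve $U_\gamma\to\CG$ of this vector field.

\subsection{Invariant subvarieties}
Let $\BU$ be a differential closure of $\ol K$. Its field of constants is $\CC$, and horizontal $\BU$-points are dense in every $D$-variety. We use the differential form of the Mordell--Lang theorem, which goes back to Buium and Hrushovski.

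\begin{theorem}[\cite{PZ,Pil}]\label{dml}
Let $V$ be an irreducible $D$-subvariety of a commutative $D$-group $G$ over $\BU$. Its stabilizer $G_V$ is a $D$-subgroup. The subgroup of $G/G_V$ generated by the image of $V-V$ is isomorphic, as a $D$-group, to $G'\times_\CC\BU$ with its trivial structure, for a connected algebraic group $G'$ over $\CC$.
\end{theorem}

\begin{corollary}\label{structure}
Let $V\subseteq G_{\ol K}$ be an irreducible $D$-subvariety. Let $q\colon A_{\ol K}\to A'$ be the quotient by $\pi(G_V)$, and let $A'_0$ be the trace of $A'$. Then $\ol{\pi(V)}=q^{-1}(P+Y_{\ol K})$ for some $P\in A'(\ol K)$ and some subvariety $Y\subseteq A'_0$. Moreover, $q\pi(v-v')\in A'_0(\CC)$ for all horizontal $v,v'\in V(\BU)$.
\end{corollary}

\begin{proof}
The homomorphism $G'_{\BU}\to A'_{\BU}$ induced by $q\pi$ factors through the maximal abelian quotient of $G'$. By the universal property of the trace, it comes from a homomorphism $G'\to A'_0$ over $\CC$. The horizontal points of $G'_\BU$ form $G'(\CC)$, so the last assertion follows.

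By density of the horizontal points, the closure of $q\pi(V)$ is a translate of some $Y_\BU$. The possible translations form a nonempty closed subset defined over $\ol K$, so one of them is a $\ol K$-point. Finally, $\ol{\pi(V)}$ is stable under $\ker q$.
\end{proof}

\subsection{Bounded contact}
For finitely generated groups, bounds of the following kind appear in \cite{BV,Bui94,Hru,Gao2}. We need all division points and an arbitrary trace.

\begin{proposition}\label{contact}
For every closed subscheme $F\subseteq A$ there is a constant $C$ such that $i_w(F,\gamma)\leq Ce_w$ for all $\gamma\in\Gamma\backslash F$ and all places $w$.
\end{proposition}

\begin{proof}
Let $I\subseteq\CO_\CG$ be the ideal of the preimage of the closure of $F$. The ideals generated by $I,\partial I,\dots,\partial^mI$ stabilize, say at $m=m_0$, to a $\partial$-stable ideal $I_\infty$. Suppose that $w\nmid S$ and $i_w(F,\gamma)>m_0$ on $U_\gamma$. Then the leaf of $\gamma$ meets the zero locus of $I_\infty$ at $w$. Hence all derivatives of the sections of $I$ along the leaf vanish at $w$, and $\gamma\in F$. This settles the places over $U$.

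Now fix a place in $S$ with parameter $z$. Embed $\ol K$ in the field of Puiseux series in $z$, with valuation $v$. Since $\Gamma$ is Galois stable, it suffices to bound the local Weil function $\lambda(F,\gamma)=i_w(F,\gamma)/e_w$ for this one embedding. Assume that $\lambda(F,\gamma_n)\to\infty$ for some $\gamma_n\in\Gamma\backslash F$. We take limits along a non-principal ultrafilter.\medskip

\noindent\textbf{Reduction to a constant subvariety.}
In the ultrapower of the Puiseux field, the sequences with $\lim v>-\infty$ form a valuation ring. Its maximal ideal consists of those with $\lim v=+\infty$. Both are stable under $\partial$, since $v(\partial a)\geq v(a)-O(1)$. So the residue field is a differential extension of $\ol K$. The sequence $(\gamma_n)$ specializes to a point $\ol\gamma$ of $A$ over this field. For a closed subset $F'$ over $\ol K$, we have $\ol\gamma\in F'$ if and only if $\lim\lambda(F',\gamma_n)=\infty$.

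The equations expressing $j_k(\gamma_n)\in G$ are preserved by specialization. Thus $j_k(\ol\gamma)$ is a horizontal point of $\pi^{-1}(F)$, and it lies on a geometric component $V$ of the zero locus of $I_\infty$. In characteristic $0$, this component is a $D$-subvariety. Apply Corollary \ref{structure} to $V$ and put $a_n=q(\gamma_n)-P$. Since $\ol{\pi(V)}\subseteq F$, we obtain
$$
a_n\notin Y_{\ol K},\qquad \lim\lambda(Y,a_n)=\infty.
$$
After a finite extension of $K$, everything is defined over $K$ and the $a_n$ lie in the division hull of $A'(K)$. Let $b_n$ be the image of $a_n$ in $A''=A'/A'_0$. One of the following cases holds on a set belonging to the ultrafilter.\medskip

\noindent\textbf{Case 1: $b_n\neq0$.}
The $b_n$ tend to $0$ for $v$. On a small neighbourhood of $0$ which is a subgroup, the formal logarithm is an injective homomorphism. Choose $N_n\geq1$ with $N_nb_n\in A''(K)$. Then $v(\log(N_nb_n))=v(\log b_n)$ is finite and tends to infinity. But $A''(K)$ is finitely generated by the Lang--N\'eron theorem. So these logarithms lie in a finite-dimensional $\CC$-vector space, on which $v$ takes finitely many values. This is a contradiction.\medskip

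\noindent\textbf{Case 2: $b_n=0$.}
Now $a_n$ is in the division hull of $A'_0(K)$, and $A'_0(K)/A'_0(\CC)$ is finitely generated. Hence $a_n$ is a formal arc $c_n+\exp(\ell_n)$, with $c_n\in A'_0(\CC)$ and $\ell_n$ in a fixed finite-dimensional subspace $W\subseteq z\,\Lie(A'_0)[[z]]$. The pairs $(c,\ell)$ whose arc has contact at least $m$ with $Y$ form a Zariski closed subset of $A'_0\times W$. These subsets decrease with $m$, hence stabilize. So an arc with large enough contact lies in $Y$, again a contradiction.
\end{proof}

\section{Ramification on generic sequences}\label{s3}
In this section we prove Proposition \ref{generic}. Fix $\{x_n\}$ and $\{\gamma_n\}$ as in its statement, and put
$$
h_n=1+\hh(\gamma_n),\qquad \delta_n=[K(\gamma_n):K]\,h_n,\qquad U_n=U_{\gamma_n}.
$$
After a reduction, $\{j_k(\gamma_n)\}$ is generic in a geometrically irreducible subvariety $V\subseteq G$ defined over $K$. Being the closure of a set of horizontal points, $V$ is a $D$-subvariety. It dominates $Z$. Let $\CV$ be its closure in $\CG$, and let $\sigma_n\colon U_n\to\CV$ be the leaf of $\gamma_n$.

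\subsection{A key lemma}
\begin{lemma}\label{key}
Let $\CV'\subseteq\CV$ be open and let $\CW\subseteq\CV'$ be closed of codimension at least $2$. Then $\#\sigma_n^{-1}(\CW)=o(\delta_n)$.
\end{lemma}

\begin{proof}
Write $\deg u$ for the number of poles of $u\in K(\gamma_n)$, counted with multiplicity. Differentiation creates no new pole on $U_n$ and raises the order of an existing one by $1$. At a place $w$ over $S$, it lowers the valuation by at most $O(e_w)$. Therefore
$$
\deg\partial u\leq2\deg u+O([K(\gamma_n):K]).
$$
The affine coordinates of $\gamma_n$ have degree $O(\delta_n)$, and so do their first $k$ derivatives. It follows that $\deg\sigma_n^*u=O(\delta_n)$ for each fixed rational function $u$ on $\CV$.

We may assume that $\CV'$ is affine, of dimension $\nu$, with coordinate ring $\CO=\CC[u_1,\dots,u_s]$. Let $\CO_m$ be the space of polynomials of degree at most $m$ in the $u_i$, and let $I$ be the ideal of $\CW$. Then $\dim\CO_m\gg m^\nu$, while the image of $\CO_m$ in $\CO/I$ has dimension $O(m^{\nu-2})$. Also $\partial\CO_m\subseteq\CO_{m+b}$ for a constant $b$.

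Fix an integer $\Lambda\geq1$. The requirements
$$
\partial^jQ\in I\qquad(0\leq j<\Lambda m)
$$
impose $O_\Lambda(m^{\nu-1})$ linear conditions on $Q\in\CO_m$. For large $m$ there is thus a nonzero solution $Q$. By genericity, $\sigma_n^*Q\neq0$ for large $n$. Since $\sigma_n$ is an integral curve, $\sigma_n^*Q$ vanishes to order at least $\Lambda m$ at each point of $\sigma_n^{-1}(\CW)$. Hence
$$
\Lambda m\cdot\#\sigma_n^{-1}(\CW)\leq\deg\sigma_n^*Q\leq m\sum_i\deg\sigma_n^*u_i\leq Cm\,\delta_n,
$$
with $C$ independent of $\Lambda$. As $\Lambda$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Step 1: almost all intersections are transversal}
A map $\CV\to\CA$ might be ramified along a divisor, or contract one, and tangency would then have codimension $1$. The stabilizer of $V$ rules this out. Let $\CZ$ be the closure of $Z$ in $\CA$.

\begin{lemma}\label{transverse}
After a reduction, there is an open subset $\CZ^\circ\subseteq\CZ$, smooth over $U$ and containing all the curves $\gamma_n(U_n)$, with the following properties.
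\begin{enumerate}
\item Its generic fibre $Z^\circ$ has trivial canonical bundle.
\item For a closed subset $\CW\subseteq\CZ^\circ$ of codimension at least $2$, we have $\#\gamma_n^{-1}(\CW)=o(\delta_n)$.
\item For a reduced divisor $\CD\subseteq\CZ^\circ$, the divisor $\gamma_n^*\CD$ has $o(\delta_n)$ multiple points.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Corollary \ref{structure} to $V$, and put $H=\pi(G_V)$. After a reduction, $\gamma_1$ and all the groups involved are defined over $K$. We may also assume that $G_V\to H$ extends to a smooth homomorphism of smooth group schemes over $U$, the first of which preserves $\CV$.

The points $y_n=q(\gamma_n-\gamma_1)$ lie in $A'_0(\CC)$. Let $Y$ be their Zariski closure. Since $Z$ is $H$-stable, the map $a\mapsto q(a-\gamma_1)$ defines a torsor
$$
p\colon\CZ\longrightarrow Y\times U
$$
under the model of $H$. Choose a smooth dense open subset $Y^\circ\subseteq Y$ with trivial canonical bundle, and set $\CZ^\circ=p^{-1}(Y^\circ\times U)$. Then (1) holds. For large $n$ we have $y_n\in Y^\circ$, and so $\gamma_n(U_n)\subseteq\CZ^\circ$.

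The map $p\pi\colon\CV\to Y\times U$ carries the vector field $\partial$ to $(0,\partial)$, since it does so along the Zariski dense family of curves $\sigma_n$. Let $\CV^\circ$ be the set of points over $Y^\circ\times U$ at which $p\pi$ is smooth. It is open and dense, and the local flow of $\partial$ preserves it and its complement. Hence $\sigma_n(U_n)\subseteq\CV^\circ$ for large $n$. The tangent spaces of $\CV^\circ$ contain the directions of $\Lie(G_V)$, which surject onto the tangent spaces of the fibres of $p$. Therefore $\pi\colon\CV^\circ\to\CZ^\circ$ is smooth.

Now (2) follows from Lemma \ref{key}. For (3), the pullback of $\CD$ to $\CV^\circ$ is reduced. Write it as $\CD_1+\CD_2$, where $\CD_1$ is the sum of its $\partial$-invariant components. A leaf meeting $\CD_1$ is contained in it, so $\sigma_n$ avoids $\CD_1$ for large $n$. If $\phi$ is a local equation of $\CD_2$, the multiple points map to the locus $\phi=\partial\phi=0$. This locus has codimension at least $2$, because $\CD_2$ is reduced and has no invariant component. Lemma \ref{key} applies again.
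\end{proof}

\subsection{Step 2: ramification and intersection numbers}
Put $X^\circ=f^{-1}(Z^\circ)$, and let $R$ be the closure in $X$ of the ramification divisor of $X^\circ\to Z^\circ$. By Lemma \ref{transverse}(1), $K_X\sim R+R'$ for a divisor $R'$ supported on $X\backslash X^\circ$.

\begin{lemma}\label{count}
After a reduction, $N_S(R+\Delta,x_n)=r_S(x_n)+o(h_n)$.
\end{lemma}

\begin{proof}
Choose a reduced divisor $D\subseteq Z^\circ$ containing the image of $(R\cup\Delta)\cap X^\circ$, and let $\CD$ be its closure in $\CZ^\circ$. Enlarge $S$ so that the model of $X$ is smooth over $U$, the map $f$ extends over $U$, and this extension is \'etale over $\CZ^\circ\backslash\CD$. There is a closed subset $\CW\subseteq\CZ^\circ$ of codimension at least $2$ outside which $\CD$ is smooth and $f$ is finite. Over a point of $\CD\backslash\CW$, the map of total spaces has the local analytic form
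$$
(z_1,z_2,\dots)\longmapsto(z_1^e,z_2,\dots),
$$
where $\CD$ is the first coordinate hyperplane.

Call $u\in U_n$ \emph{bad} if $\gamma_n(u)\in\CW$ or if $u$ is a multiple point of $\gamma_n^*\CD$. By Lemma \ref{transverse}, there are $o(\delta_n)$ bad points. Let $w$ be a place of $K(x_n)$ over a point $u$ which is not bad. We claim that
\begin{equation}\label{local}
i_w(R+\Delta,x_n)=e_w-1+\min\{1,i_w(\Delta,x_n)\}.
\end{equation}
Indeed, over $U$ the curve with function field $K(x_n)$ is the normalization of a component of the pullback of $f$ to $U_n$. If $\gamma_n(u)\notin\CD$, both sides vanish. Otherwise $z_1^e$ is a parameter at $u$, so $z_1$ is a parameter at $w$. Then $e_w=e$, $i_w(R,x_n)=e-1$ and $i_w(\Delta,x_n)\leq1$. This proves \eqref{local}.

Over $\CZ^\circ$, the divisor $R+\Delta$ is bounded by a multiple of $f^*\CD$. So Proposition \ref{contact} shows that both sides of \eqref{local} are $O(e_w)$ when $u$ is bad. Since $\sum_{w\mid u}e_w=[K(x_n):K(\gamma_n)]$, the total normalized contribution of the bad points is $o(\delta_n)/[K(\gamma_n):K]=o(h_n)$.
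\end{proof}

Let $E$ be any prime divisor of $X$. Applying Proposition \ref{contact} to $f(E)\subsetneq Z$ gives, for large $n$ and every $w$,
\begin{equation}\label{atS}
i_w(E,x_n)\leq Ce_w.
\end{equation}
Hence $h_E(x_n)=N_S(E,x_n)+O(1)$. Moreover $N_S(E,x_n)=0$ if $E$ misses $X^\circ$, because $\gamma_n(U_n)\subseteq\CZ^\circ$. We conclude that
$$
h_{K_X+\Delta}(x_n)=N_S(R+\Delta,x_n)+O(1)=r_S(x_n)+o(h_n)+O(1).
$$
This proves Proposition \ref{generic}(1).

We may assume that the finitely many critical divisors are defined over $K$. Each of them either misses $X^\circ$ or is a component of $R+\Delta$. So every critical $E$ satisfies
\begin{equation}\label{critical}
N_S(E,x_n)\leq r_S(x_n)+o(h_n).
\end{equation}
There is no additive constant in \eqref{critical}, and this is what the last step uses.

\subsection{Step 3: the case of bounded height}
Assume now that $r_S(x_n)\to0$ and $\gamma_n\to\xi$. Fix a critical divisor $E$. Since $h_n$ is bounded, \eqref{critical} gives $N_S(E,x_n)\to0$.\medskip

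\noindent\textbf{Choice of a model.}
Take a projective model $\CX$ on which $E$ extends to an effective Cartier divisor $\CE_0$, equal over $U$ to the closure of $E$. By \eqref{atS}, there is an integer $m$ such that $x_n$ meets $\CE_0$ to order at most $me_w$ at each $w$ over $S$. Let $\CX_S$ be the sum of the fibres over $S$. Blow up the ideal $\CO(-\CE_0)+\CO(-m\CX_S)$, and subtract the exceptional divisor from the pullback of $\CE_0$. We obtain an effective Cartier divisor $\CE$ with generic fibre $E$ which the $x_n$ do not meet over $S$. Thus
\begin{equation}\label{small}
h_\CE(x_n)=N_S(E,x_n)\longrightarrow0.
\end{equation}
Write $\CE=\CM_1-\CM_2$ with $\CM_1,\CM_2$ ample, and let $\CF$ be the class of a fibre.\medskip

\noindent\textbf{Two standard inequalities.}
We use nef adelic line bundles, that is, uniform limits of nef $\QQ$-line bundles on models \cite{Zha95,Gub}. Intersection numbers over finite extensions of $K$ are normalized by the degree. Let $\ol L$ be $L$ with its canonical metric, and put $d=\dim X$. For $\gamma\in\Gamma$, let $\ol L_\gamma$ be the pullback of $\ol L$ by $f-\gamma$. It is nef, and its height function is $\hh(f(x)-\gamma)$.

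First, Zhang's inequality (cf.\ \cite[\S4]{Gub}) says that $(\ol L|_D)^{\dim D+1}\geq\deg_L(D)\,\mu(D,0)$ for each subvariety $D$ of $A_{\ol K}$. Apply it to $D=f(E)-\gamma$, which has dimension $d-1$. On every higher model, $\CE$ is the closure of $E$ plus an effective vertical divisor. So the projection formula gives
\begin{equation}\label{zhang}
\ol L_\gamma^{\,d}\cdot\CE\ \geq\ (\ol L_\gamma|_E)^d\ \geq\ \mu(f(E),\gamma).
\end{equation}
Second, if $\ol L_1,\ol L_2$ are nef and $\ol L_1^{\,d+1}>(d+1)\ol L_1^{\,d}\cdot\ol L_2$, then $h_{\ol L_1}\geq h_{\ol L_2}$ outside a proper closed subset. This follows from Siu's bigness criterion \cite[Theorem 2.2.15]{Laz} on approximating models, the strict inequality absorbing the error of approximation.\medskip

\noindent\textbf{The variational argument.}
Suppose that $\mu(f(E),\xi)>0$. Put $\ell=(f^*L)^d>0$. By \eqref{zhang} and continuity, there are a rational number $a>0$ and a bounded neighbourhood $\Omega$ of $\xi$ such that
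$$
\ol L_\gamma^{\,d}\cdot\CE\geq2a\ell\qquad\text{for all }\gamma\in\Gamma\text{ with class in }\Omega.
$$
By the theorem of the cube, $\ol L_\gamma+\ol L_{-\gamma}$ is numerically equal to $2\ol L_0+2\hh(\gamma)\CF$. Both summands are nef. So all intersection numbers of $\ol L_\gamma,\CM_1,\CM_2,\CF$ are bounded uniformly for these $\gamma$.

For a rational number $0<s<1$, consider the nef classes $\ol L_\gamma+s\CM_1$ and $s(\CM_2+a\CF)$. Expanding, we find
\begin{align*}
(\ol L_\gamma+s\CM_1)^{d+1}&-(d+1)(\ol L_\gamma+s\CM_1)^d\cdot s(\CM_2+a\CF)\\
&\geq(d+1)s\,\bigl(\ol L_\gamma^{\,d}\cdot\CE-a\ell\bigr)-Cs^2\ \geq\ (d+1)a\ell s-Cs^2,
\end{align*}
with $C$ independent of $\gamma$. Fix $s$ so small that the last expression is positive. For each $\gamma$ as above, genericity now gives
$$
\hh(\gamma_n-\gamma)+s\,h_\CE(x_n)\geq sa
$$
for all large $n$. By \eqref{small}, the limit of this inequality is $\hh(\xi-\gamma)\geq sa$. This is false when $\gamma$ is close to $\xi$, and such $\gamma$ exist because $\Gamma/\Gamma_0$ is a $\QQ$-vector space. Hence $\mu(f(E),\xi)=0$, and Proposition \ref{generic} is proved.\qed

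\section{Proof of the main theorem}\label{s4}
We use the geometric Bogomolov conjecture in characteristic $0$.

\begin{theorem}[\cite{CGHX}]\label{bogomolov}
A subvariety $D$ of an abelian variety over $\ol K$ is special if and only if $\mu(D,0)=0$.
\end{theorem}

We need a version centred at a real point. It is a statement of ``Mordell--Lang plus Bogomolov'' type (cf.\ \cite{Poo,Liu}), which we derive with the Faltings--Zhang map.

\begin{lemma}\label{translate}
Let $D\subseteq A_{\ol K}$ be a subvariety with $\mu(D,\xi)=0$, and let $q\colon A_{\ol K}\to A'$ be the quotient by its stabilizer. Then $q(\xi)$ is the class of a point $P\in A'(\ol K)$. Moreover, $D-\gamma$ is special for every $\gamma\in A(\ol K)$ with $\hh(q(\gamma)-P)=0$.
\end{lemma}

\begin{proof}
Put $D'=q(D)$. We claim that $q(\xi)$ is the class of a point $P$ such that $D'-P$ comes from a subvariety of the trace $A'_0$. This is clear if $D'$ is a point. Otherwise $D'$ is of general type by Ueno's theorem, since its stabilizer is trivial. For large $m$, the map
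$$
\alpha_m\colon(D')^m\longrightarrow(A')^{m-1},\qquad(y_1,\dots,y_m)\longmapsto(y_2-y_1,\dots,y_m-y_1)
$$
is birational onto its image $D_m$ by \cite[Lemma 3.1]{Zha98}. The hypothesis gives $\mu(D_m,0)=0$, so $D_m$ is special. It is of general type and contains $0$. Hence it comes from a subvariety of $(A'_0)^{m-1}$.

Choose a $\CC$-point of $D_m$ with a single preimage $(y_1,\dots,y_m)$, and put $P=y_1$. The fibre of $D_{m+1}\to D_m$ over this point is $D'-P$. Therefore $D'-P=Y_{\ol K}$ for a subvariety $Y\subseteq A'_0$.

Now $\alpha_m\colon Y^m\to D_m$ is a birational morphism over $\CC$, so it pulls an ample bundle back to a big one. On a constant abelian variety, the canonical height of a point is the normalized degree of the corresponding map from a curve. It follows that $\hh(y_1)\leq C\,\hh(\alpha_m(y_1,\dots,y_m))$ on a dense open subset of $Y^m_{\ol K}$, with no additive constant. Take all the $y_i$ arbitrarily close to $q(\xi)-P$, with the tuple in this open set. We get $\hh(q(\xi)-P)=0$, which proves the claim.

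If $\hh(q(\gamma)-P)=0$, then points of height $0$ are dense in $D'-q(\gamma)$. They lift to $\Gamma_0$, and torsion points are dense in $\ker q$. So $\Gamma_0$ is dense in $D-\gamma$, which is therefore special.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}}\medskip

\noindent(1) If the assertion fails for some $\varepsilon$, then by \S\ref{notation} there is a generic sequence in $X_\Gamma$ with $|h_{K_X+\Delta}(x_n)-r_S(x_n)|>\varepsilon\hh(\gamma_n)+n$. This contradicts Proposition \ref{generic}(1).\medskip

\noindent(2) If the inequality fails for every $c$, there is a generic sequence in $X_\Gamma$ with $r_S(x_n)=o(1+\hh(\gamma_n))$. Since $K_X+\Delta$ is big, $h_{K_X+\Delta}(x_n)\geq c_0\hh(\gamma_n)-O(1)$ for some $c_0>0$. By Proposition \ref{generic}(1), $\hh(\gamma_n)$ is bounded along a subsequence. Passing to a further subsequence, we get $r_S(x_n)\to0$ and $\gamma_n\to\xi\in(\Gamma/\Gamma_0)_\RR$.

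Let $D_1,\dots,D_l$ be $Z$ and the images of the critical divisors. By genericity and Proposition \ref{generic}(2), $\mu(D_i,\xi)=0$ for all $i$. Lemma \ref{translate} provides quotients $q_i$ and points $P_i$. Modulo points of height $0$, the equations $q_i(\gamma)=P_i$ form a $\QQ$-linear system in the unknown $\gamma\in\Gamma/\Gamma_0$. It has the real solution $\xi$, so it has a rational solution $\gamma$. Then all the $D_i-\gamma$ are special, contrary to the hypothesis.\medskip

\noindent(3) After extending $K$, enlarging $S$ and translating $f$, we may assume that $Z$ and the images of the critical divisors are special. The components of the singular locus of $Z$ are special too, since $Z$ is the preimage of a torsion translate of a constant variety under a quotient map. Let $F\subsetneq Z$ be the union of the singular locus and of the images of the critical divisors. By purity of the branch locus, the normalization $X'$ of $Z$ in $K(X)$ is \'etale over $Z\backslash F$. Enlarge $S$ so that this cover extends to a finite \'etale cover of $\CZ\backslash\ol F$, where $\ol F$ is the closure of $F$ in $\CA$, and so that $f$ extends over $U$.

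At a place of good reduction, specialization is injective on points of height $0$. Indeed, it is injective on the trace, so its kernel is torsion, and it is injective on torsion. Apply this to $A/H$ for each component $\tau+H+Y_{\ol K}$ of $F$. If $a\in\Gamma_0$ meets the closure of this component over $U$, it has the same specialization in $A/H$ as some $\tau+y$ with $y\in Y(\CC)$. Hence $a$ lies in the component.

So the points of the dense set $\Gamma_0\cap(Z\backslash F)$ avoid $\ol F$ over $U$. Their lifts to $X'$ are unramified outside $S$. Those in the open set where $X\to X'$ is an isomorphism give a dense subset of $X$. These points avoid $\Delta$ over $U$, because $f(\Delta)\subseteq F$.\qed\medskip

\noindent\textbf{Proof of Corollary \ref{finite}}\medskip

\noindent Otherwise there are distinct points $x_n\notin\Sp(X)$ above $\Gamma$ with $d_S(x_n)=o(1+\hh(f(x_n)))$. After a reduction, they are generic in a geometrically irreducible subvariety $X_1\not\subseteq\Sp(X)$ of positive dimension. By the theorem of Ueno and Kawamata (cf.\ \cite[Corollary 4.3]{XY1}), $X_1$ is of general type. By Theorem \ref{main}(2), a resolution of $X_1$ is $\Gamma$-special.

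Since $A_0=0$, the image $f(X_1)$ is a translate of an abelian subvariety $H$. The image of a critical divisor would be a translate of an abelian subvariety of codimension $1$ in $H$, and $H$ would contain an elliptic curve. So there is no critical divisor. By purity, the normalization of $X_1$ is \'etale over $H$, which is impossible for a variety of general type.\qed\medskip

\noindent\textbf{Proof of Corollary \ref{hilbert}}\medskip

\noindent After a reduction, $\Gamma\subseteq A(K_S)$, and the geometric Galois closure $\widetilde X\to A$ is defined over $K$ together with its group $\Pi$. Let $N\subseteq\Pi$ be the subgroup generated by the inertia groups of prime divisors. Since $f$ has no nontrivial \'etale subcover, $N$ acts transitively on the sheets of $f$.

By Corollary \ref{finite} and the simplicity of $A$, only finitely many $\gamma\in\Gamma$ lie in the branch locus. Take any other $\gamma$ whose fibre is reducible over $K_S$. The image $\Pi'\subseteq\Pi$ of ${\rm Gal}(\ol K/K_S)$ at $\gamma$ is intransitive, so it does not contain $N$. Thus $\widetilde X/\Pi'\to A$ is ramified, and it has a $K_S$-point over $\gamma$.

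The special set of $\widetilde X/\Pi'$ is empty. Indeed, a non-constant rational map to it from an abelian variety would induce a smooth surjection onto the simple variety $A$, forcing the cover to be unramified. There are finitely many subgroups $\Pi'$, and Corollary \ref{finite} finishes the proof.\qed\medskip

\noindent\textbf{Proof of Corollary \ref{ih}}\medskip

\noindent Take $X=A$, $\Delta=D$ and $\Gamma=\Gamma_0$, with $S$ so large that $\Gamma_0\subseteq A(K_S)$. A dense set of integral points contains a generic sequence with $r_S(x_n)=0$. Proposition \ref{generic}(2), with $\xi=0$, and Theorem \ref{bogomolov} then show that every geometric component of $D$ is special.\qed

\end{document}
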